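\documentclass[12pt]{amsart}
\usepackage{amsmath,amscd,amsthm,amssymb,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{out}{Outline}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\St}{\mathbb S}

\begin{document}
\title[Homology manifolds without normal bundles]{Dissection of Poincar\'e spaces, and homology manifolds without normal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Poincar\'e complex of dimension at least six is homotopy equivalent to a closed ANR homology manifold if and only if its periodic total surgery obstruction vanishes. No assumption is made on the Spivak fibration. It follows that in each dimension $\ge 7$ there is a closed ANR homology manifold whose Spivak fibration has no Euclidean reduction. This decides the conflict, found by Hebestreit, Land, Weiss and Winges, between the existence theorem of Bryant, Ferry, Mio and Weinberger and the reduction theorem of Ferry and Pedersen. The main tool is a {\it dissection} of a Poincar\'e space into reducible pieces.
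\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the 1990s, surgery theory was extended from manifolds to ANR homology manifolds. The extension was founded on two assertions.
\begin{enumerate}[(I).]
\item A Poincar\'e complex of dimension $\ge 6$ whose periodic total surgery obstruction vanishes is homotopy equivalent to a closed ANR homology manifold \cite{BFMW}.
\item The Spivak fibration of a closed ANR homology manifold reduces to a stable Euclidean bundle \cite[thm.~16.6]{FP}.
\end{enumerate}
In 2024, Hebestreit, Land, Weiss and Winges \cite{HLWW} found a Poincar\'e complex whose obstruction vanishes but whose Spivak fibration has no reduction. Hence (I) and (II) cannot both hold. The construction of \cite{BFMW} starts from a degree one normal map, and in the erratum \cite{Err} its results are restricted to spaces whose Spivak fibration is reducible. To our knowledge, this left both assertions undecided.

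We show that (I) is true and (II) is false.

Our point of view is that of Poincar\'e embedding theory \cite{Klein99,Klein26}, in which a Poincar\'e space is studied by writing it as a union of Poincar\'e triads. A union of homology manifolds along faces is a homology manifold, whereas reductions of a spherical fibration over the pieces need not fit together. We therefore cut a given Poincar\'e complex into pieces that are reducible, and apply the corrected theorem of \cite{BFMW} to one piece at a time.

\subsection{The Existence Theorem}
A {\it homology $n$-manifold} will mean a compact finite-dimensional ANR $V$ with a closed subset $\partial V$, such that $V$ has the integral local homology of $\R^n$ at the points of $V-\partial V$ and trivial local homology at the points of $\partial V$. We require $\partial V$ to be a homology $(n-1)$-manifold with empty boundary. We call $V$ {\it closed} if $\partial V=\emptyset$.

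All Poincar\'e spaces in this paper are homotopy finite. A Poincar\'e pair $(Y,\partial Y)$ is {\it reducible} if its Spivak fibration $\nu_Y\colon Y\to BG$ lifts to $B\mathrm{Top}$.

Let $\LL$ be the $4$-periodic quadratic $L$-spectrum of $\Z$. The structure groups of a connected space $X$ are defined by the assembly sequence
\[
\cdots\to H_n(X;\LL)\to L^h_n(\Z[\pi_1X])\to \St_n(X)\to H_{n-1}(X;\LL)\to\cdots .
\]
An $n$-dimensional Poincar\'e complex $X$ has a {\it periodic total surgery obstruction} $s(X)\in\St_n(X)$ \cite[\S\S17, 25]{Ranicki}. Likewise, a homotopy equivalence $g\colon V'\to V$ of closed homology $n$-manifolds has an invariant $s(g)\in \St_{n+1}(V)$ (see \S\ref{subsec:tso}).

\begin{bigthm}[Existence Theorem]\label{A}
Let $n\ge 6$.
\begin{enumerate}[\rm (i).]
\item A connected $n$-dimensional Poincar\'e complex $X$ is homotopy equivalent to a closed homology manifold if and only if $s(X)=0$.
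\item If $V$ is a closed connected homology $n$-manifold, then every element of $\St_{n+1}(V)$ has the form $s(g)$ for a homotopy equivalence $g\colon V'\to V$ of closed homology manifolds.
\end{enumerate}
\end{bigthm}

\begin{rem}
The reducible case of Theorem \ref{A}, in its form relative to the boundary, is due to Bryant, Ferry, Mio and Weinberger. It is an input to our proof, and is stated as Theorem \ref{thm:BFMW}.

The original classification in \cite{BFMW} also asserts that $s(g)$ determines $g$ up to $h$-cobordism. We do not prove this uniqueness statement when $V$ is not reducible.
\end{rem}

\subsection{Dissections}
If a space is covered by subspaces $X_0,\dots,X_r$, we write $X_S=\bigcap_{i\in S}X_i$ for non-empty $S\subset\{0,\dots,r\}$.

\begin{defn}
A {\it dissection} of order $r$ of a connected $n$-dimensional Poincar\'e complex $X$ is a homotopy equivalence
\[
X_0\cup\dots\cup X_r\xrightarrow{\ \simeq\ } X
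\]
in which each $X_S$, with the faces $X_{S\cup\{i\}}$ for $i\notin S$, is a Poincar\'e ad of dimension $n+1-|S|$. The fundamental classes are required to be compatible with each other and with that of $X$.

The dissection is {\it good} if each $X_S$ is connected and reducible, and $\pi_1X_S\to\pi_1X$ is an isomorphism.
\end{defn}

A dissection of order one is a codimension-zero Poincar\'e embedding of $X_1$ in $X$, with complement $X_0$.

\begin{bigthm}[Dissection Theorem]\label{B}
Let $X$ be a connected finite $n$-dimensional Poincar\'e complex which is covered by subcomplexes $K_0,\dots,K_r$, where $1\le r\le n-6$. Assume that each $K_i$ contains the $2$-skeleton, and that $\nu_X$ reduces to a stable PL bundle over each $K_i$. Then $X$ has a good dissection of order $r$.

In particular, every connected Poincar\'e complex of dimension $\ge 8$ has a good dissection.
\end{bigthm}

\begin{rem}
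The idea of assembling Poincar\'e spaces from manifold pieces goes back to Levitt \cite{Levitt} and to the patch spaces of Jones \cite{Jones}. Theorem \ref{B} is in the spirit of the Poincar\'e transversality theory of Hausmann and Vogel \cite{HV}. We give a direct proof that does not use Poincar\'e surgery.
\end{rem}

\subsection{Applications}
Let $t(X)$ be Ranicki's obstruction to the reducibility of $X$; it is recalled in \S\ref{subsec:t}. A simply connected Poincar\'e complex of dimension $\ge5$ is homotopy equivalent to a topological manifold precisely when $t(X)=0$. For homology manifolds, only the prime $2$ matters.

\begin{bigthm}\label{C}
A simply connected Poincar\'e complex $X$ of dimension $n\ge 6$ is homotopy equivalent to a closed homology manifold if and only if $t(X)$ has odd order. This is the case whenever $X$ has the mod $2$ homology of $S^n$.
\end{bigthm}

The next result determines the dimensions in which (II) fails.

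\begin{bigthm}\label{D}
Every closed homology manifold of dimension $\le 6$ is reducible. For each $n\ge 7$ there is a closed homology $n$-manifold which is not reducible.

In fact, there is a simply connected closed homology $7$-manifold $V$ such that every map to $V$ from a closed oriented topological $7$-manifold has degree divisible by $3$.
\end{bigthm}

The observation that $s(X)$ can vanish when $t(X)$ does not is due to \cite{HLWW}. What is new in Theorems \ref{C} and \ref{D} is that such complexes are realized by homology manifolds.

\begin{out}
Section \ref{sec:prelim} collects what we need about the total surgery obstruction and states the reducible case. Section \ref{sec:handles} contains a lemma on handle subtraction. Theorem \ref{B} is proved in Section \ref{sec:B} and Theorem \ref{A} in Section \ref{sec:A}. The applications are deduced in Section \ref{sec:CD}.
\end{out}

\section{Preliminaries}\label{sec:prelim}

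\subsection{Conventions}
For Poincar\'e ads and their gluing we refer to \cite[ch.~2]{Wall}. Orientation characters are suppressed from the notation. Maps are replaced by inclusions into mapping cylinders without comment. Homology of a space over a connected space $X$ is taken with coefficients in $\Z[\pi]$, $\pi=\pi_1X$, unless we say otherwise. Such a space is {\it full} if it is connected and its fundamental group maps isomorphically to $\pi$.

The union of two homology manifolds along a common codimension-zero submanifold of their boundaries is a homology manifold. This follows from the sum theorem for ANRs and the Mayer--Vietoris sequence in local homology.

\subsection{The total surgery obstruction}\label{subsec:tso}
For a pair $(K,K')$, the groups $\St_*(K,K')$ are the relative terms of the assembly map $H_*(K,K';\LL)\to L^h_*(K,K')$. They fit into a long exact sequence of the pair. If $K$ and $K'$ are connected and $\pi_1K'\cong\pi_1K$, the relative $L$-groups vanish. In that case there is a natural isomorphism
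\begin{equation}\label{eqn:pipi}
\St_m(K,K')\cong H_{m-1}(K,K';\LL).
\end{equation}

\begin{defn}
A Poincar\'e triad $(Y;\partial_0Y,\partial_1Y)$ of compact finite-dimensional ANRs is {\it admissible} if $\partial_1Y$ is a homology manifold with boundary $\partial_0Y\cap\partial_1Y$. Either face may be empty. A Poincar\'e pair whose boundary is a homology manifold is regarded as an admissible triad with $\partial_0Y=\emptyset$.

A {\it bordism} of admissible triads is a Poincar\'e bordism of triads whose part between the faces $\partial_1$ is a bordism of homology manifolds.
\end{defn}

The following is a combination of standard constructions. We go through it to make clear that no reduction of the Spivak fibration is involved.

\begin{prop}\label{prop:s}
An admissible triad of dimension $m$ has an invariant $s(Y)\in\St_m(Y,\partial_0Y)$, which is Ranicki's when $\partial_1Y=\emptyset$, with the following properties.
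\begin{enumerate}[\rm (i).]
\item $\partial s(Y)=s(\partial_0Y)\in \St_{m-1}(\partial_0Y)$.
\item For a map $(Y,\partial_0Y)\to(K,K')$, the image of $s(Y)$ in $\St_m(K,K')$ is additive under disjoint union and invariant under bordism over $(K,K')$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider first a polyhedron $Y$ with a spherical fibration and a normal invariant of degree $m$. Ranicki \cite[\S17]{Ranicki} makes the desuspended mapping cone of the duality map into an $(m-1)$-dimensional quadratic complex which is locally Poincar\'e over $Y$. If $Y$ is a Poincar\'e space, the assembly of this complex is contractible, so it defines a class in the relative term of the assembly map. The construction applies to ads and commutes with passage to faces. It also applies to locally finite polyhedra and controlled assembly maps \cite[app.~C]{Ranicki}.

Now let $V=\partial_1Y$. After adding a collar on $V$, set $Y^\circ=Y-V$. Let $\mathcal B$ be the category of equivariant, locally finite geometric $\Z$-modules on the universal cover of $Y^\circ$, with morphisms continuously controlled at the preimage of $V$. Filtering by the modules with cocompact support gives a map of long exact sequences
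\[
\begin{CD}
H_m(Y;\LL)@>>> H^{\mathrm{lf}}_m(Y^\circ;\LL)@>>> H_{m-1}(V;\LL)\\
@VVV @VVV @VV{\cong}V\\
L^h_m(\Z[\pi_1Y])@>>> L_m(\mathcal B)@>>> L_m(\text{germs at }V).
\end{CD}
\]
The right vertical map is an isomorphism by \cite[\S\S4--5]{CP}. No change of decoration occurs, since the Whitehead group, the reduced projective class group and the negative $K$-groups of the trivial group vanish. Hence the relative terms of the middle assembly map are the groups $\St_*(Y)$. The same holds for each face, and therefore for pairs.

The space $Y^\circ$ is equivalent, with control at $V$, to a locally finite polyhedron. A homology manifold satisfies Poincar\'e duality with arbitrarily small control \cite[\S2]{Quinn}, so the duality map of $(Y^\circ,\partial_0Y^\circ)$ is an equivalence in $\mathcal B$. Thus Ranicki's construction for this pair defines a class $s(Y)\in\St_m(Y,\partial_0Y)$. Statement (i) is its compatibility with faces. Statement (ii) follows by applying the construction to a bordism, with control at its homology manifold face.
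\end{proof}

\begin{cor}\label{cor:s}\
\begin{enumerate}[\rm (i).]
\item $s(Y)$ is invariant under homotopy equivalences of triads which are homeomorphisms on $\partial_1Y$. It vanishes if $Y$ is a triad of homology manifolds.
\item {\rm (Sum Formula).} Suppose that $Y$ is the union of admissible triads $Y'$ and $Y''$ along a common face, lying either in $\partial_0$ of both or in $\partial_1$ of both. If $Y\to K$ carries $\partial_0Y'$ and $\partial_0Y''$ into $K'$, then $s(Y)=s(Y')+s(Y'')$ in $\St_m(K,K')$.
\item Suppose that $Y$ and $\partial_0Y$ are connected and $\pi_1\partial_0Y\cong\pi_1Y$. Make $Y\times D^j$ admissible by setting $\partial_1(Y\times D^j)=\partial_1Y\times D^j$. Then, up to sign, $s(Y)$ corresponds to $s(Y\times D^j)$ under the suspension isomorphism provided by \eqref{eqn:pipi}.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), use as bordisms the mapping cylinder and $Y\times I$, respectively. In the second case $Y\times\{1\}$ is counted as part of the homology manifold face. For (ii), let $F$ be the common face and write $Y\times\{1\}$ as $Y'\cup (F\times I)\cup Y''$. This makes $Y\times I$ a bordism from $Y$ to $Y'\amalg Y''$. For (iii) it suffices to treat $j=1$, which follows from Proposition \ref{prop:s}(i) and the Sum Formula.
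\end{proof}

Let $g\colon V'\to V$ be a homotopy equivalence of $m$-dimensional triads of homology manifolds which is a homeomorphism on $\partial_1$. Its mapping cylinder is an admissible triad whose face $\partial_0$ is the mapping cylinder of $\partial_0V'\to\partial_0V$. We denote the invariant of this triad by
\[
s(g)\in\St_{m+1}(V,\partial_0V).
\]
By the Sum Formula, $s(g)$ is additive under composition.

\subsection{The reducible case}
Suppose that $(Y,V)$ is a reducible Poincar\'e pair and $V$ is a homology manifold. There is then a degree one normal map to $Y^\circ$. It has a controlled surgery obstruction in $L_m(\mathcal B)$, whose image in $\St_m(Y)$ is $\pm s(Y)$ (cf.~\cite[thm.~17.4]{Ranicki}). So $s(Y)=0$ if and only if this surgery obstruction lies in the image of the assembly map. This is the hypothesis under which homology manifolds are constructed in \cite{BFMW}.

\begin{thm}[{\cite[Main Theorem and \S8]{BFMW}, \cite{Err}}]\label{thm:BFMW}
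Let $m\ge 6$.
\begin{enumerate}[\rm (i).]
\item Let $(Y,V)$ be a connected reducible Poincar\'e pair of dimension $m$, where $V$ is a closed homology manifold, possibly empty. If $s(Y)=0$ in $\St_m(Y)$, then $Y$ is homotopy equivalent relative to $V$ to a homology manifold with boundary $V$.
\item Let $V$ be a connected reducible homology $m$-manifold, possibly with boundary. Then every element of $\St_{m+1}(V)$ is $s(g)$ for a homotopy equivalence $g\colon V'\to V$ of homology manifolds which is a homeomorphism on the boundary.
\end{enumerate}
\end{thm}

\begin{rem}
In \cite{BFMW} the theorem is phrased for simple homotopy equivalences. The form above follows from the Rothenberg sequence, since the terms $\hat H^*(\Z/2;\mathrm{Wh}(\pi))$ are accounted for by varying the simple homotopy type of the Poincar\'e pair relative to its boundary.
\end{rem}

We need the version with a free face.

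\begin{lem}\label{lem:triad}
Let $Y$ be a reducible admissible triad of dimension $m\ge7$, with $Y$ and $\partial_0Y$ connected.
\begin{enumerate}[\rm (i).]
\item If $s(Y)=0$, then $Y$ is homotopy equivalent relative to $\partial_1Y$ to a triad of homology manifolds.
\item If $Y$ is a triad of homology manifolds, then every $\theta\in\St_{m+1}(Y,\partial_0Y)$ is $s(g)$ for an equivalence $g\colon Y'\to Y$ of such triads relative to $\partial_1Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). Since $s(\partial_0Y)=\partial s(Y)=0$, Theorem \ref{thm:BFMW}(i) lets us assume that $\partial_0Y$ is a homology manifold. The pair $(Y,\partial Y)$ now has an invariant in $\St_m(Y)$. Its image in $\St_m(Y,\partial_0Y)$ is zero, so it comes from $\St_m(\partial_0Y)$. By Theorem \ref{thm:BFMW}(ii) and the Sum Formula, we can make it zero by attaching the mapping cylinder of a suitable equivalence to $\partial_0Y$. Now apply Theorem \ref{thm:BFMW}(i) to $Y$.

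(ii). Realize $\partial\theta\in\St_m(\partial_0Y)$ by an equivalence to $\partial_0Y$, and attach its mapping cylinder to $Y$. The invariant of the resulting pair is, up to sign, the image of $\partial\theta$ in $\St_m(Y)$, which is zero. Theorem \ref{thm:BFMW}(i) gives an equivalence of triads $g$ with $\partial s(g)=\partial\theta$. Then $\theta-s(g)$ comes from $\St_{m+1}(Y)$. Realize it by Theorem \ref{thm:BFMW}(ii) and compose with $g$.
\end{proof}

\subsection{The obstruction to reducibility}\label{subsec:t}
Let $\LL\langle1\rangle$ be the $1$-connective cover of $\LL$. We recall the following from \cite[\S\S15--17]{Ranicki}. A stable spherical fibration $\eta$ over a finite complex $K$, normalized to have virtual dimension zero, has a natural class
\[
t(\eta)\in H^1(K^\eta;\LL\langle1\rangle)
\]
which vanishes if and only if $\eta$ lifts to $B\mathrm{Top}$. Its image in symmetric $L$-theory is zero. For a Poincar\'e complex $X$ of dimension $n$, let $t(X)\in H_{n-1}(X;\LL\langle1\rangle)$ be the Spanier--Whitehead dual of $t(\nu_X)$. Then $t(X)$ and $s(X)$ have the same image in $H_{n-1}(X;\LL)$.

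We also use the facts that $\LL_{(2)}$ is a product of Eilenberg--Mac\,Lane spectra, that $\LL[\frac12]\simeq KO[\frac12]$, and that symmetrization is an equivalence after inverting $2$ \cite{TW}.

\begin{lem}\label{lem:t}
Let $X$ be a connected $n$-dimensional Poincar\'e complex with $s(X)=0$. Then:
\begin{enumerate}[\rm (i).]
\item $t(X)$ has odd order;
\item the pullback of $\nu_X$ to any finite complex of dimension $\le4$ has a PL reduction;
\item if $n\le 6$, then $X$ is reducible.
\end{enumerate}
\end{lem}

\begin{proof}
At the prime $2$ the map $\LL\langle1\rangle\to\LL$ is split injective. This proves (i).

If $\dim K\le4$, then $H^1(K^\nu;\LL\langle1\rangle)=H^3(K;\Z/2)$, so the pullback of $t(\nu_X)$ vanishes by (i). The map $G/\mathrm{PL}\to G/\mathrm{Top}$ is an isomorphism on $\pi_i$ for $i\le3$. Hence the obstructions to PL and to Top reductions agree on $K$. This proves (ii).

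Let $n\le6$ and invert $2$. Then $t(X)$ lies in $H_{n-5}(X;\Z[\frac12])$ and comes from $H_n(X;\pi_0\LL)$. So it is a multiple of the value on $[X]$ of the first $k$-invariant of $KO[\frac12]$. The latter is the operation $\pm\beta P^1$ at the prime $3$. By duality, this value is zero if $\langle P^1y,[X]\rangle=0$ for every integral torsion class $y$ of degree $n-4$, twisted by the orientation character. For $n\le5$ we have $P^1y=0$ by instability. For $n=6$, the class $P^1y$ is the reduction of the torsion class $y^3$, which evaluates to zero on $[X]$. Together with (i), this gives $t(X)=0$.
\end{proof}

\subsection{Covers}
The following is the usual covering from the theory of Lusternik--Schnirelmann category.

\begin{lem}\label{lem:cover}
Let $X$ be a compact polyhedron of dimension $n$, let $d\ge2$, and set $r=\lfloor n/(d+1)\rfloor$. Then some triangulation of $X$ is covered by subcomplexes $K_0,\dots,K_r$, each of which contains the $2$-skeleton and is homotopy equivalent to a finite complex of dimension $\le d$.
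\end{lem}

\begin{proof}
Triangulate $X$. In the first barycentric subdivision, let $L_i$ be the full subcomplex on the barycenters of the simplices $\sigma$ with $\lfloor \dim\sigma/(d+1)\rfloor=i$. Then $\dim L_i\le d$. The simplicial neighborhoods of the $L_i$ in the second subdivision cover $X$ and deformation retract to the $L_i$. Add the $2$-skeleton of the second subdivision to each of them.
\end{proof}

\subsection{Blocks}\label{subsec:blocks}
Both main proofs proceed through a dissection in the same order. List the non-empty subsets of $\{1,\dots,r\}$ as $S_1,\dots,S_N$ in order of non-increasing cardinality. For such a subset $S$, write $S0=S\cup\{0\}$, and let $\Delta^S$ be the simplex with vertex set $S$. We regard $X_S$ as a triad with
\[
\partial_0X_S=X_{S0},\qquad \partial_1X_S=\bigcup_{S\subsetneq T\subset\{1,\dots,r\}}X_T .
\]
The {\it block} $B_S=X_S\times\Delta^S$ is an $n$-dimensional Poincar\'e triad with
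\[
\partial_0B_S=(X_{S0}\times\Delta^S)\cup (X_S\times\partial\Delta^S),\qquad \partial_1B_S=\partial_1X_S\times\Delta^S .
\]
Take the union of the blocks in $(\bigcup X_i)\times\Delta^{\{1,\dots,r\}}$. Attach $X_0$ to it by means of the mapping cylinder of the projection $\bigcup_S X_{S0}\times\Delta^S\to X_0$. The result is homotopy equivalent to $X$. Set
\[
B^a=\bigcup_{b\le a}B_{S_b},\qquad R^a=X_0\cup\bigcup_{b>a}B_{S_b}\qquad(0\le a\le N).
\]
These are Poincar\'e pairs with a common boundary. We have $R^0\simeq X$ and $R^N\simeq X_0$. For $S=S_a$,
\begin{equation}\label{eqn:blocks}
B^a=B^{a-1}\cup_{\partial_1B_S}B_S,\qquad R^{a-1}=B_S\cup_{\partial_0B_S}R^a .
\end{equation}
The spaces $B^{a-1}$ and $\partial_1X_S$ involve only the triads indexed by $S_1,\dots,S_{a-1}$.

Suppose that the strata involved are full. Then, by the van Kampen theorem, so are $B^a$, $R^a$, $\partial_1X_S$ and their boundaries, whenever they are non-empty.

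\section{Subtracting handles}\label{sec:handles}

For a map of pairs $\phi\colon(W,W_0)\to(K,K')$, set
\[
H_*(\phi)=H_*(K,W\cup_{W_0}K').
\]
When the face $W_0$ is allowed to vary, these groups can be killed slightly beyond the middle dimension. The method is Wall's handle subtraction \cite[thm.~1.4 and ch.~4]{Wall}. The corresponding step for Poincar\'e spaces is the embedding of middle-dimensional handles in \cite{Klein26}.

We use Hudson's embedding theorem \cite[thm.~8.2]{Hudson} in the following case. If $Q$ is a connected PL $m$-manifold, $i\le m-3$, and $(Q,\partial Q)$ is $(2i-m+1)$-connected, then every map $(D^i,S^{i-1})\to(Q,\partial Q)$ is homotopic through maps of pairs to a proper PL embedding.

\begin{lem}\label{lem:subtract}
Let $(K,K')$ be a $2$-connected pair of connected finite complexes and let $\xi$ be a stable PL bundle over $K$. Let $(W;W_0,W_1)$ be a compact PL triad of dimension $m\ge7$, with a map $\phi\colon(W,W_0)\to(K,K')$ and an isomorphism $\nu_W\cong\phi^*\xi$. After a normal bordism relative to $W_1$, we may assume that $W$ and $W_0$ are full over $K$ and that
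\[
H_i(\phi)=0\quad\text{for } i\le\lceil m/2\rceil+1 .
\]
\end{lem}

\begin{proof}
Let $l=\lfloor m/2\rfloor\ge3$. By surgery below the middle dimension \cite[thm.~1.2]{Wall}, first on $W_0$ and then on $W$, we make $W_0\to K'$ $\lfloor (m-1)/2\rfloor$-connected and $W\to K$ $l$-connected. Both maps are then $3$-connected. Consequently $H_i(\phi)=0$ for $i\le l$, and
\begin{itemize}
\item[$(*)$] $W$ and $W_0$ are full, $(W,W_0)$ is $2$-connected, and $W_0\to K'$ is $(l-1)$-connected.
\end{itemize}
Suppose that $(*)$ holds and that $H_*(\phi)$ vanishes through degree $i$, where $l\le i\le\lceil m/2\rceil$. Then $H_{i+1}(\phi)$ is finitely generated. So it suffices to kill one element $x\in H_{i+1}(\phi)$ while preserving these conditions.

By the Hurewicz theorem, $x$ lies in $\pi_{i+1}(K,W\cup_{W_0}K')$. Since $i\le 2+(l-1)$, the Blakers--Massey theorem shows that
\[
\pi_i(W,W_0)\to\pi_i(W\cup_{W_0}K',K')
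\]
is onto. Hence $x$ is represented by a map $(D^i,S^{i-1})\to(W,W_0)$, together with a deformation of its image in $K$ into $K'$. We have $i\le m-3$ and $2i-m+1\le2$. By Hudson's theorem applied to $W-W_1$, we may take the disk to be embedded away from $W_1$.

Let $H\cong D^i\times D^{m-i}$ be a regular neighborhood of the disk. Use the deformation to homotope $\phi$, relative to $W_1$, until $\phi(H)\subset K'$. Let $W'$ be the closure of $W-H$, let $W_0'$ be the closure of $\partial W'-W_1$, and let $\phi'$ be the restriction of $\phi$. Then $\phi'$ is normally bordant to $\phi$ relative to $W_1$. Moreover,
\[
W'\cup_{W_0'}K'\simeq W\cup_{W_0\cup H}K'\simeq (W\cup_{W_0}K')\cup e^{i+1},
\]
where the new cell represents $x$. Thus $x$ has been killed and the lower groups still vanish.

It remains to verify $(*)$. The complement of the $(i-1)$-sphere maps to $W_0$ by an $(m-i-1)$-connected map, and $m-i\ge l$. The space $W_0'$ is obtained from that complement by attaching cells of dimension $\ge l$. So $W_0'\to K'$ is $(l-1)$-connected, and in particular $W_0'$ is full. So is $W'$, because the disk has codimension $\ge3$. Finally, $H_*(W',W_0')=H_*(W,W_0\cup H)$ vanishes in degrees $\le2$, so $(W',W_0')$ is $2$-connected.
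\end{proof}

\section{Proof of Theorem \ref{B}}\label{sec:B}

The last sentence of the theorem follows from the rest. Indeed, $X$ is homotopy equivalent to an $n$-dimensional polyhedron, and every spherical fibration over a $2$-complex has a PL reduction. Apply Lemma \ref{lem:cover} with $d=2$, noting that $\lfloor n/3\rfloor\le n-6$ for $n\ge8$.

Let $K_0,\dots,K_r$ be as in the theorem. Every $K_S$ contains the $2$-skeleton, so it is full and $(K_S,K_{S0})$ is $2$-connected. In analogy with \S\ref{subsec:blocks}, set
\[
K^a=K_0\cup\bigcup_{b>a}K_{S_b}\times\Delta^{S_b},
\]
where $K_{S0}\times\Delta^S$ is attached to $K_0$ by the projection. Then $K^N=K_0$. The projection $K^0\to X$ is a homotopy equivalence, and we identify $K^0$ with $X$.

Let $\nu=\nu_X$. For a pair $(A,A')$ over $X$, set
\[
h_*(A,A')=\pi_*(A^\nu/A'^\nu),
\]
and let $\rho\in h_n(X)$ be the normal invariant. If $S=S_a$ and $j=|S|-1$, then excision gives
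\begin{equation}\label{eqn:excision}
h_q(K^{a-1},K^a)\cong h_{q-j}(K_S,K_{S0}).
\end{equation}

A {\it normal structure} on a Poincar\'e ad $Y$ over $X$ is an identification of $\nu_Y$ with the pullback of $\nu$. Given such a structure, a map $(Y,\partial Y)\to(A,A')$ carries the normal invariant of $Y$ to a class $[Y]\in h_*(A,A')$. If $\xi$ is a PL reduction of $\nu$ over $A$, the Pontryagin--Thom construction identifies $h_*(A,A')$ with the bordism group of PL manifolds over $(A,A')$ whose normal bundle is pulled back from $\xi$.

\subsection{The blocks}

\begin{lem}\label{lem:blocks}
For the non-empty subsets $S\subset\{1,\dots,r\}$ there are Poincar\'e triads $(X_S;X_{S0},\partial_1X_S)$ of dimension $m_S=n+1-|S|$, fitting together as in \S\ref{subsec:blocks}, with compatible maps $\phi_S\colon(X_S,X_{S0})\to(K_S,K_{S0})$ and compatible normal structures, such that
\begin{enumerate}[\rm (i).]
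\item $X_S$ and $X_{S0}$ are full;
\item $H_i(\phi_S)=0$ for $i\le\lceil m_S/2\rceil+1$;
\item for each $a$, the class $[B^a]\in h_n(X,K^a)$ is the image of $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that the triads indexed by $S_1,\dots,S_{a-1}$ have been constructed. Let $S=S_a$ and $m=m_S\ge7$. The union $P=\partial_1X_S$ of the earlier $X_T$ with $T\supsetneq S$ is already defined. It is an $(m-1)$-dimensional Poincar\'e pair over $(K_S,K_{S0})$ with a normal structure.

The boundary of $B^{a-1}$ is the union of $P\times\Delta^S$ and a part that maps into $K^a$. Therefore
\[
\partial\colon h_n(X,K^{a-1})\to h_{n-1}(K^{a-1},K^a)\cong h_{m-1}(K_S,K_{S0})
\]
sends $[B^{a-1}]$ to $\pm[P]$. Since $[B^{a-1}]$ comes from $h_n(X)$, we get $[P]=0$.

Choose a PL reduction $\xi$ of $\nu$ over $K_S$. It need not be related to the reductions used at earlier stages. Together with the normal structure, $\xi$ determines a degree one normal map $(W_1,\partial W_1)\to(P,\partial P)$. If $P$ is non-empty, then $P$ and $\partial P$ are full and $\dim P\ge6$. By the $\pi$-$\pi$ theorem \cite[thm.~3.3]{Wall}, we may take the normal map to be a homotopy equivalence of pairs. If $P$ is empty, take $W_1$ to be empty.

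As $[P]=0$, there is a PL triad $(W;W_0,W_1)$ with a normal map $(W,W_0)\to(K_S,K_{S0})$ extending the one on $W_1$. Define $(X_S,X_{S0})$ by attaching the mapping cylinder of $(W_1,\partial W_1)\to(P,\partial P)$ to $(W,W_0)$. This gives a Poincar\'e triad whose normal structure extends that of $P$.

The class $[B^a]$ and the image of $\rho$ agree in $h_n(X,K^{a-1})$. By \eqref{eqn:excision}, their difference comes from $h_m(K_S,K_{S0})$. We remove it by taking the disjoint union of $(W,W_0)$ with a PL manifold pair. This achieves (iii). Finally, Lemma \ref{lem:subtract} achieves (i) and (ii) by a normal bordism relative to $W_1$, which does not change $[B^a]$.
\end{proof}

\subsection{The complement}
Write $B=B^N$ and $Z=\partial B$, and set
\[
l=\lfloor n/2\rfloor,\qquad c=\lceil n/2\rceil+1=n-l+1 .
\]
We have a map $\phi\colon(B,Z)\to(X,K_0)$. Filter its target by the $K^a$ and its source by the spaces $Z\cup\bigcup_{b>a}B_{S_b}$. On the filtration quotients, $\phi$ induces the $j$-fold suspensions of the maps $\phi_S$, where $j=|S|-1$. Since $\lceil (n-j)/2\rceil+1+j\ge c$, we conclude that
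\begin{equation}\label{eqn:conn}
H_i(\phi)=H_i(X,B\cup_ZK_0)=0\quad\text{for } i\le c .
\end{equation}

The next lemma supplies a complement for $B$ in $X$. Its last step is modelled on Klein's truncation argument \cite[\S4]{Klein99}.

\begin{lem}\label{lem:complement}
There is a factorization $Z\to X_0\to K_0$, with $X_0$ finite and full, such that $B\cup_ZX_0\to X$ is a homotopy equivalence.
\end{lem}

\begin{proof}
By Lemma \ref{lem:blocks}(iii), $[Z]=0$ in $h_{n-1}(K_0)$. Choose a PL reduction of $\nu$ over $K_0$. It gives a degree one normal map $M\to Z$, and $M$ bounds a PL manifold $W$ with a normal map to $K_0$. Set
\[
Q'=Z\cup_MW,\qquad X'=B\cup_ZQ' ,
\]
and let $f\colon X'\to X$ be the resulting map. The space $X'$ need not be a Poincar\'e complex, but the normal invariants of $B$ and $W$ glue to a class in $h_n(X')$. After adding a closed manifold to $W$, we may assume that $f$ sends this class to $\rho$. By surgery on the interior, we may also assume that $W\to K_0$ is $l$-connected.

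We claim that for every coefficient system on $X$,
\begin{equation}\label{eqn:dim}
H^i(X,X')=0\quad\text{for } i>c .
\end{equation}
Pulling back along $f$, capping with the class of $X'$, and pushing forward gives a ladder of long exact sequences
\[
\begin{CD}
H^{n-q}(X,B)@>>>H^{n-q}(X)@>>>H^{n-q}(B)\\
@VVuV @VV{\cong}V @VVvV\\
H_q(K_0)@>>>H_q(X)@>>>H_q(X,K_0),
\end{CD}
\]
which commutes up to sign. The middle map is Poincar\'e duality for $X$. The map $v$ is Poincar\'e duality for $(B,Z)$ followed by $\phi_*$, so it is an isomorphism for $q<c$ by \eqref{eqn:conn}. Hence $u$ is an isomorphism for $q<c-1$, and in particular for $q<l$. On the other hand, $u$ factors as
\[
H^{n-q}(X,B)\xrightarrow{f^*}H^{n-q}(X',B)=H^{n-q}(W,M)\cong H_q(W)\to H_q(K_0),
\]
and the last map is an isomorphism for $q<l$. So $f^*\colon H^i(X,B)\to H^i(X',B)$ is an isomorphism for $i\ge c$. This proves \eqref{eqn:dim}.

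Attach finitely many cells of dimension $\le c-1$ to $Q'$ to obtain a $(c-1)$-connected map $Q''\to K_0$. Then $Q''$ and $X''=B\cup_ZQ''$ are full, and \eqref{eqn:dim} holds with $X''$ in place of $X'$. Consider the exact sequence
\[
H_i(K_0,Q'')\to H_i(X,X'')\to H_i(X,B\cup_ZK_0).
\]
By \eqref{eqn:conn}, $H_i(X,X'')=0$ for $i<c$, and
\begin{equation}\label{eqn:onto}
\pi_c(K_0,Q'')\cong H_c(K_0,Q'')\to H_c(X,X'')
\end{equation}
is onto. By \cite[lem.~2.3]{Wall}, the module $H_c(X,X'')$ is finitely generated and stably free, and it is the only homology of the pair. We make it free by wedging trivially mapped $(c-1)$-spheres onto $Q''$. Now lift a basis through \eqref{eqn:onto}, and let $X_0$ be the result of attaching the corresponding $c$-cells to $Q''$. Then $B\cup_ZX_0\to X$ is an isomorphism on $\pi_1$ and on homology with coefficients in $\Z[\pi]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
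Both $X\simeq B\cup_ZX_0$ and $(B,Z)$ satisfy Poincar\'e duality, with compatible fundamental classes. Every coefficient system on $X_0$ extends to $X$, because $X_0$ is full. By the five lemma, $(X_0,Z)$ is a Poincar\'e pair. Collapsing the simplices $\Delta^S$ gives a dissection of $X$ whose strata are full. Each stratum maps to $X$ through some $K_i$, and its Spivak fibration is the pullback of $\nu$. So each stratum is reducible.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:A}

The condition $s(X)=0$ is necessary by Corollary \ref{cor:s}(i). Assume from now on that it holds. If $n=6$, then $X$ is reducible by Lemma \ref{lem:t}(iii), and both parts of Theorem \ref{A} follow from Theorem \ref{thm:BFMW}.

Let $n\ge7$ and $r=\lfloor n/5\rfloor$, so that $1\le r\le n-6$. Take $X$ to be an $n$-dimensional polyhedron. By Lemma \ref{lem:cover} with $d=4$, Lemma \ref{lem:t}(ii) and Theorem \ref{B}, there is a good dissection of $X$ of order $r$. All of its strata have dimension $\ge6$.

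Say that a good dissection is {\it realized through stage $a$} if $X_S$ is a triad of homology manifolds for $S=S_1,\dots,S_a$. Then $B^a$ is a homology manifold, by \eqref{eqn:blocks}. Hence so is $\partial R^a=\partial B^a$, and
\[
s(R^a)\in\St_n(R^a)
\]
is defined.

Suppose that the dissection is realized through stage $a-1$, and let $S=S_a$ and $m=\dim X_S\ge7$. Then $X_S$ and $B_S$ are admissible triads. All the spaces involved are full. So \eqref{eqn:pipi}, \eqref{eqn:blocks} and excision give isomorphisms
\[
e\colon\St_{m+i}(X_S,X_{S0})\xrightarrow{\cong}\St_{n+i}(B_S,\partial_0B_S)\xrightarrow{\cong}\St_{n+i}(R^{a-1},R^a).
\]
By Corollary \ref{cor:s}(iii), we may fix the signs so that the first map sends the invariant of a triad to the invariant of its product with $\Delta^S$.

Given an equivalence of triads $g\colon V\to X_S$ relative to $\partial_1X_S$, we may {\it replace} $X_S$ by $V$. That is, we substitute $(V,\partial_0V)$ for $(X_S,X_{S0})$ in the diagram of strata, and enlarge the later strata by mapping cylinders so that all maps are again inclusions. The result is an equivalent good dissection with the same $B^{a-1}$. In particular, $s(R^{a-1})$ is unchanged.

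\begin{lem}\label{lem:change}
Suppose that the dissection is realized through stage $a$, and let $g\colon V\to X_S$ be an equivalence of triads of homology manifolds relative to $\partial_1X_S$. Then replacing $X_S$ by $V$ changes $s(R^a)$ by $\pm\partial e(s(g))$, where the sign does not depend on $g$.
\end{lem}

\begin{proof}
Let $C$ be the mapping cylinder of $g$. Up to homotopy equivalence relative to the boundary, the new $R^a$ is obtained from the old one by attaching $\partial_0(C\times\Delta^S)$ along the homology manifold $\partial_0B_S$. By the Sum Formula and Proposition \ref{prop:s}(i), the invariant changes by
\[
\pm s(\partial_0(C\times\Delta^S))=\pm\partial s(C\times\Delta^S)=\pm\partial e(s(g)).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:extend}
Suppose that a good dissection with strata of dimension $\ge6$ is realized through stage $b$, and that $s(R^b)=0$. Then it is equivalent, relative to $B^b$, to a dissection all of whose strata are homology manifolds.
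\end{lem}

\begin{proof}
We use descending induction on $b$. If $b=N$, then $R^b\simeq X_0$ is reducible, and Theorem \ref{thm:BFMW}(i) applies.

Let $b=a-1$ and $S=S_a$. By \eqref{eqn:blocks} and the Sum Formula, the image of $s(R^{a-1})$ in $\St_n(R^{a-1},R^a)$ is $e(s(X_S))$. Therefore $s(X_S)=0$. Since $X_S$ is reducible, Lemma \ref{lem:triad}(i) lets us replace it by a triad of homology manifolds.

The dissection is now realized through stage $a$, and $B_S$ is a homology manifold. By the Sum Formula again, $s(R^a)$ maps to $s(R^{a-1})=0$ in $\St_n(R^{a-1})$. By exactness,
\[
s(R^a)=\partial e(\theta)\quad\text{for some }\theta\in\St_{m+1}(X_S,X_{S0}).
\]
By Lemma \ref{lem:triad}(ii), both $\theta$ and $-\theta$ are invariants of equivalences to $X_S$. By Lemma \ref{lem:change}, one of the two replacements makes $s(R^a)=0$. The inductive hypothesis now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
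(i). Apply Lemma \ref{lem:extend} with $b=0$, using $s(R^0)=s(X)=0$. The resulting space $B^N\cup X_0$ is a closed homology manifold homotopy equivalent to $X$.

(ii). Since $s(g)$ is additive under composition, we may replace $V$ by any homotopy equivalent closed homology manifold. By the proof of (i), we may thus assume that $V=R^0$ for a good dissection whose strata are homology manifolds of dimension $\ge6$. We prove the following for all such dissections, by descending induction on $a$:
\begin{itemize}
\item[] Every $\theta\in\St_{n+1}(R^a)$ is the invariant, on $R^a$, of an equivalence from another such dissection which is the identity on $B^a$.
\end{itemize}
The case $a=0$ is the assertion to be proved, and the case $a=N$ is Theorem \ref{thm:BFMW}(ii).

Let $\theta\in\St_{n+1}(R^{a-1})$ and let $\bar\theta$ be its image in $\St_{n+1}(R^{a-1},R^a)$. Using Lemma \ref{lem:triad}(ii), replace $X_{S_a}$ along an equivalence with invariant $e^{-1}\bar\theta$. As $\partial\bar\theta=0$, Lemma \ref{lem:change} shows that $s(R^a)$ is still zero. Lemma \ref{lem:extend} then completes the replacement to an equivalence $g$ from a dissection by homology manifolds. By the Sum Formula, $s(g)\in\St_{n+1}(R^{a-1})$ maps to $\bar\theta$. Hence $\theta-s(g)$ comes from $\St_{n+1}(R^a)$. Realize it by the inductive hypothesis, applied to the source of $g$, and compose with $g$.
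\end{proof}

\section{Proof of Theorems \ref{C} and \ref{D}}\label{sec:CD}

\begin{proof}[Proof of Theorem \ref{C}]
Necessity follows from Theorem \ref{A} and Lemma \ref{lem:t}(i).

Since $X$ is simply connected, the assembly map is split surjective, and $\St_n(X)$ is the reduced group $\tilde H_{n-1}(X;\LL)$. Under this identification $s(X)$ is the image of $t(X)$. The class $t(X)$ dies in symmetric $L$-theory, so $s(X)$ vanishes after inverting $2$. If $t(X)$ has odd order, then $s(X)$ also vanishes at $2$. So $s(X)=0$ and Theorem \ref{A} applies.

If $X$ has the mod $2$ homology of $S^n$, then $\tilde H_{n-1}(X;\LL)_{(2)}\cong\pi_{-1}\LL_{(2)}=0$. Again $s(X)=0$.
\end{proof}

Let $P=S^2\cup_3e^3$, and let $\alpha_1\in\pi_6(S^3)$ be an element of order $3$. It is detected by the Steenrod operation $P^1$.

\begin{lem}\label{lem:gamma}
There is a class $\gamma\in\pi_6(P)$ which the pinch map $P\to S^3$ sends to $\alpha_1$.
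\end{lem}

\begin{proof}
Localize at $3$. Let $F$ be the homotopy fiber of the pinch map and $\delta\colon\Omega S^3\to F$ the connecting map. We must show that $\delta$ is zero on $\pi_5$. By the Wang sequence, $F$ has one cell in each even dimension, and $\delta$ has degree $3$ in each positive even dimension. Comparing cup squares shows that the $4$-skeleton $F^{(4)}$ has Hopf invariant $3$, up to a unit.

The circle bundle over $F^{(4)}$ which kills $\pi_2$ is therefore of the form $(S^3\cup_3e^4)\cup e^5$. The groups $\pi_4$ and $\pi_5$ of $S^3\cup_3e^4$ vanish: they vanish for $S^3$, the fiber of the pinch map to $S^4$ has $5$-skeleton $S^3$, the group $\pi_5(S^4)$ is zero, and $\pi_4(S^4)$ injects into $\pi_3$ of that fiber. So the $5$-cell splits off, and $\pi_5(F^{(4)})\cong\Z_{(3)}$ is torsion-free.

The $4$-skeleton of $\Omega S^3$ is $\mathbb{CP}^2$, and the $6$-cell is attached by $3a$ for a generator $a$ of $\pi_5(\mathbb{CP}^2)$. Let $\psi$ be the attaching map of the $6$-cell of $F$. Since $\delta$ has degree $3$ on the $6$-cells, we have $3\delta_*a=3\psi$ in $\pi_5(F^{(4)})$. Hence $\delta_*a=\psi$, which is zero in $\pi_5(F)$.
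\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
A closed homology manifold has $s=0$ by Corollary \ref{cor:s}(i). In dimensions $\le6$ it is therefore reducible, by Lemma \ref{lem:t}(iii).

Let $M$ be the double of a regular neighborhood of $P$ in $\R^7$. This is a simply connected closed $7$-manifold which retracts onto $P$ and has the mod $2$ homology of $S^7$. Write $M\simeq M_0\cup_\varphi e^7$ with $P\subset M_0$, and set
\[
X=M_0\cup_{\varphi+\gamma}e^7 ,
\]
with $\gamma$ as in Lemma \ref{lem:gamma}. There is a map $X\to M_0\cup_\varphi e^7\cup_\gamma e^7$, extending the identity of $M_0$, which carries the top class to the sum of the top classes of $M$ and $P\cup_\gamma e^7$.

In $P\cup_\gamma e^7$, a product of two classes of positive degree and total degree $7$ is zero, since one of the factors has degree $4$, $5$ or $6$. Hence $X$ has the same cup product pairing as $M$, and is a Poincar\'e complex. By Theorem \ref{C}, it is homotopy equivalent to a closed homology manifold $V$.

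Let $y\in H^3(X;\Z)=H^3(M;\Z)$ be the pullback of a generator of $H^3(P;\Z)=\Z/3$. Then $P^1y$ vanishes on $M$ and is non-zero on $P\cup_\gamma e^7$. Therefore
\begin{equation}\label{eqn:P1}
\langle P^1y,[V]\rangle\ne0\in\Z/3 .
\end{equation}

Now let $f\colon N\to V$ be a map from a closed oriented topological $7$-manifold. On $H^3(N;\Z/3)$, the operation $P^1$ is multiplication by the Wu class $v\in H^4(N;\Z/3)$. This is a characteristic class of the stable normal bundle. At the prime $3$, the space $B\mathrm{STop}$ agrees with $K(\Z,4)$ through dimension $7$, so $v$ is the reduction of a class with coefficients in $\Z_{(3)}$. Since $f^*y$ is a torsion class, it follows that
\[
0=\langle v\cup f^*y,[N]\rangle=\langle P^1f^*y,[N]\rangle=\deg(f)\,\langle P^1y,[V]\rangle .
\]
By \eqref{eqn:P1}, the degree of $f$ is divisible by $3$.

A reduction of $\nu_V$ would give a degree one normal map to $V$, by topological transversality. So $V$ is not reducible. Neither is $V\times T^{n-7}$ for $n\ge7$, because its Spivak fibration restricts to $\nu_V$.
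\end{proof}

\end{document}
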